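\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Interpolating varieties]{Interpolating varieties for the Drury--Arveson space and geometry of curves in the unit ball}
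\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine all analytic subsets $V$ of the unit ball of $\bC^d$ on which every bounded holomorphic function is the restriction of a multiplier of the Drury--Arveson space. We show that this happens if and only if $V$ has dimension at most one, a natural boundary measure of $V$ is a Carleson measure, and holomorphic functions extend from $V$ with uniform bounds on pseudohyperbolic balls of a fixed size. Equivalently, the Drury--Arveson space restricts to the Hardy space of $V$. Nothing is assumed about the singularities, the topology or the boundary behaviour of $V$. The theorem extends the characterization of interpolating sequences to arbitrary varieties, and it solves the isomorphism problem for multiplier algebras whenever one of the two varieties is of this kind.
\end{abstract}

\maketitle

\section{Introduction}

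This paper is concerned with the way in which the geometry of a subset of the unit ball governs the Hilbert function space and the multiplier algebra that the Drury--Arveson space induces on it. For finite sets a quantitative theory was developed by Ofek, Pandey and Shalit \cite{OPS}, with a view to the isomorphism problem for infinite dimensional quotients. Here the sets are arbitrary analytic varieties. We take for granted the basic theory of complete Pick spaces \cite{AM} and of analytic sets \cite{Chirka,GR}.

\subsection{Background on the isomorphism problem}
Fix $2\le d<\infty$, and let $\bB=\bB_d$ be the open unit ball of $\bC^d$. The Drury--Arveson space $H^2_d$ has the reproducing kernel $k(z,w)=(1-\langle z,w\rangle)^{-1}$, and $\cM_d$ is its multiplier algebra. For $V\subseteq\bB$ put $\cH_V=H^2_d|_V$ and $\cM_V=\Mult(\cH_V)=\cM_d|_V$. By a \emph{variety} we mean any closed analytic subset of $\bB$. A function on a variety is \emph{holomorphic} if it is locally the restriction of a holomorphic function of $d$ variables.

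Under mild hypotheses, an isomorphism between $\cM_V$ and $\cM_W$ is composition with a biholomorphism \cite[Theorem 5.6]{DRS15}. The isomorphism problem asks when the converse holds; see the survey \cite{SS}. It holds for homogeneous varieties \cite{DRS11,Hartz12}. The other classical positive results identify $\cM_V$ with an algebra that does not depend on the embedding, namely the algebra $H^\infty(V)$ of bounded holomorphic functions on $V$. Let us call $V$ \emph{interpolating} if $\cM_V=H^\infty(V)$.

For discrete $V$ this is the usual notion of an interpolating sequence. Aleman, Hartz, McCarthy and Richter \cite{AHMR} extended Carleson's theorem by proving that a sequence is interpolating if and only if it is separated and $\sum_{x\in V}(1-\|x\|^2)\delta_x$ is a Carleson measure. Alpay, Putinar and Vinnikov \cite{APV} proved that a properly embedded disc is interpolating when the embedding extends to a $C^2$ embedding of the closed disc which is transversal to the sphere. This was extended to finitely connected planar domains in \cite{ARS} and to finite Riemann surfaces in \cite{KMS}. Davidson, Hartz and Shalit \cite{DHS} showed that transversality is automatic here, and that the conclusion can fail when just two boundary points are identified; see also \cite{Mironov}.

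\subsection{What this paper is about}
We answer the question \emph{which varieties are interpolating}. The results on curves quoted above give sufficient conditions. They rest on Fredholm theory, so they need a smooth boundary and finite topology, and they do not bound the norm of the isomorphism in geometric terms. We allow singularities, infinite genus, infinitely many components and arbitrary behaviour at the sphere. In the spirit of \cite{OPS}, we also control the Banach--Mazur distances between the spaces and between the algebras by geometric constants.

\subsection{Main results}
Suppose that $\dim V\le 1$. Write $V=V_0\cup V_1$, where $V_0$ is the set of isolated points and $V_1$ is a curve. If $V_1$ has finite area, then the measures $\frac1{2\pi i}\langle dz,z\rangle$ on $V_1\cap\{\|z\|=s\}$ converge as $s\to1$ to a measure on the sphere. Adding $\sum_{x\in V_0}(1-\|x\|^2)\delta_x$ we obtain the \emph{boundary measure} $\sigma_V$. We say that $V$ is \emph{Carleson} if $V_1$ has finite area and there is a constant $C_V$ such that
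\[
\int|p|^2\,d\sigma_V\le C_V\|p\|^2_{H^2_d}\quad\text{for all polynomials } p .
\]
Let $B(a,r)$ be the pseudohyperbolic ball with centre $a$ and radius $r$. We say that $V$ has the \emph{local extension property} if there are $0<r<R<1$ and $M$ such that, for every $a\in\bB$, every $f\in H^\infty(V\cap B(a,R))$ agrees on $V\cap B(a,r)$ with a holomorphic function on $B(a,r)$ that is bounded by $M\|f\|_\infty$. For a sequence this just means that it is separated.

Our principal result, Theorem \ref{thm:main}, states that for every variety $V$,
\[
\cM_V=H^\infty(V)\iff \dim V\le1,\ V\text{ is Carleson, and $V$ has the local extension property},
\]
and that this happens exactly when $\cH_V$ is the Hardy space of $V$. Corollary \ref{cor:iso} draws the consequence for the isomorphism problem. For curves in $\bB_2$, Corollary \ref{cor:plane} replaces the local extension property by the requirement that two sheets never merge in the limit. It also shows that these are exactly the curves on which von Neumann's inequality holds up to a constant. Our bounds are uniform, but they come from compactness and are not explicit. We do not treat $d=\infty$.

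Sections \ref{sec:geometry} and \ref{sec:division} establish a corona theorem in the Hardy space of $V$. In Section \ref{sec:main} we write this space as the cokernel of an operator valued multiplier $\Theta$, and we build an extension operator from the cofactor matrix of $\Theta$. Several ideas are borrowed. The use of limits of translates is Beurling's. The $\dbar$-estimate adapts Wolff's proof of the corona theorem \cite[Chapter VIII]{Garnett} and uses Uchiyama's lemma. Adjugates of characteristic functions come from the theory of weak contractions \cite[Chapter VIII]{SzNF}, and curvature with bounded potential appears as a criterion for similarity in \cite{KT}. The use of the column-row property in interpolation goes back to \cite{AHMR,Hartz23}.

\section{Preliminaries}\label{sec:pre}

\subsection{Automorphisms and multipliers}
Put $\tau(z)=1-\|z\|^2$ and $\hat k_a=\tau(a)^{1/2}k(\cdot,a)$. Let $\Pi_a$ be the orthogonal projection onto a complex line through $0$ and $a$, and let
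\[
\Psi_a(z)=\frac{a-\Pi_az-\tau(a)^{1/2}\Pi_a^\perp z}{1-\langle z,a\rangle}
\]
be the involution that exchanges $0$ and $a$ \cite[Section 2.2]{Rudin}. Then $B(a,r)=\Psi_a(r\bB)$ and $\tau_a:=\tau\circ\Psi_a=|\hat k_a|^2\tau$. On $B(x,\frac12)$ we have $\frac13<\tau_a/\tau_a(x)<3$. The map $U_ah=(h\circ\Psi_a)\hat k_a$ is unitary on $H^2_d$, and $\Psi_a$ is a contractive row multiplier. We shall need three theorems on multipliers of $H^2_d$.

\begin{enumerate}
\item[(M1)] The projection onto a closed invariant subspace of $H^2_d\otimes\ell^2$ has the form $M_\Theta M_\Theta^*$ for a contractive operator valued multiplier $\Theta$ \cite{MT}.
\item[(M2)] Let $\Phi$ be a function from a set $X\subseteq\bB$ to the square summable rows. If the kernel $(C^2\Phi(x)\Phi(y)^*-1)k(x,y)$ is positive on $X$, then there is a column multiplier $\psi$ of norm at most $C$ with $\Phi\psi=1$ on $X$. For finite $X$ this follows from \cite[Theorem 8.57]{AM} and the complete Pick property, and the general case follows by weak-$*$ compactness.
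\item[(M3)] The norm of a sequence of multipliers as a row is at most its norm as a column \cite[Theorem 1.2]{Hartz23}.
\end{enumerate}

\subsection{The Hardy space of a variety of dimension at most one}
Calculus on $V_1$ is carried out on its normalization $\Sigma$, an open and possibly disconnected Riemann surface. Subsets of $\bB$ are identified with their preimages in $\Sigma$. We write $\Delta u=\frac i{2\pi}\partial\dbar u$. If $t$ is a local coordinate and $\alpha$ is a vector valued form $a\,dt$ or $a\,d\bar t$, we write $|\alpha|^2=\|a\|^2\frac i{2\pi}dt\wedge d\bar t$. Put
\[
A=|dz|^2=-\Delta\tau,\qquad A_a=|d\Psi_a|^2=-\Delta\tau_a,\qquad \omega=-\Delta\log\tau .
\]
Thus $\pi A$ is Euclidean area, $\omega$ is invariant under $\Aut(\bB)$, and
\begin{equation}\label{eq:metric}
\tau^2\omega=\tau A+|\partial\tau|^2\le A .
\end{equation}

Let $\Sigma_s=\{\|z\|<s\}\subseteq\Sigma$. We only use those $s$ which are regular values of $\|z\|$ and for which $\partial\Sigma_s$ contains no singular point of $V_1$; almost every $s$ qualifies. If $\phi$ vanishes on $\partial\Sigma_s$, Green's formula reads
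\begin{equation}\label{eq:green}
\frac i{2\pi}\int_{\partial\Sigma_s}u\,\partial\phi=\int_{\Sigma_s}(\phi\,\Delta u-u\,\Delta\phi).
\end{equation}
Let $\sigma_s$ be the positive measure $\frac i{2\pi}\partial\tau$ on $\partial\Sigma_s$. The choice $\phi=q_s:=s^2-\|z\|^2$ gives
\begin{equation}\label{eq:LP}
\int u\,d\sigma_s=\int_{\Sigma_s}(uA+q_s\Delta u).
\end{equation}
Taking $u\in C^2(\overline\bB)$ we see that the measures $\sigma_s$ converge when $V_1$ has finite area, as was claimed in the introduction.

\begin{definition}
The \emph{Hardy space} $H^2(V)$ consists of the holomorphic functions $f$ on $V$ for which
\[
\|f\|^2=\lim_{s\to1}\int|f|^2d\sigma_s+\sum_{x\in V_0}\tau(x)|f(x)|^2<\infty .
\]
\end{definition}

By \eqref{eq:LP} the integrals increase to $\int_\Sigma(|f|^2A+\tau|df|^2)$. Locally uniform limits of holomorphic functions on a variety are holomorphic \cite[Chapter V]{GR}, so $H^2(V)$ and $H^\infty(V)$ are complete. A holomorphic row or column which is bounded by $1$ is a contractive multiplier of $H^2(V)$. By Fatou's lemma, $V$ is Carleson with constant $C_V$ if and only if $\|h\|^2_{H^2(V)}\le C_V\|h\|^2$ for all $h\in H^2_d$.

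\begin{lemma}\label{lem:invariance}
Suppose that $1\in H^2(V)$. Then $U_a$ is unitary from $H^2(\Psi_aV)$ onto $H^2(V)$, and $\tau(x)|f(x)|^2\le\|f\|^2$ for $f\in H^2(V)$ and $x\in V$.
\end{lemma}

\begin{proof}
Both claims are clear on $V_0$, so assume that $V=V_1$. For fixed $a$, the ratios $A_a/A$ and $\tau_a/\tau$ are bounded above and below. Hence the conditions $g\in H^2(V)$, $g\hat k_a\in H^2(V)$ and $g\circ\Psi_a\in H^2(\Psi_aV)$ are equivalent. Formula \eqref{eq:green} with $\phi=q_s|\hat k_a|^2=\tau_a-(1-s^2)|\hat k_a|^2$ gives
\[
\int|g\hat k_a|^2d\sigma_s=\int_{\Sigma_s}\left(|g|^2A_a+q_s|\hat k_a|^2|dg|^2+(1-s^2)|g|^2|d\hat k_a|^2\right).
\]
Since $|d\hat k_a|^2/A$ is bounded, the first claim follows on letting $s\to1$. It reduces the second claim to $x=0$. The function $\phi=\log(s^2/\|z\|^2)$ is positive on $\Sigma_s$ and satisfies $-\Delta\phi\ge\delta_0$, so \eqref{eq:green} gives $|f(0)|^2\le s^{-2}\int|f|^2d\sigma_s$.
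\end{proof}

It follows that the Carleson constant is invariant under $\Aut(\bB)$. Testing on $h=1$, and then using \eqref{eq:green} with $u=1$ and Lelong's monotonicity theorem, we get
\begin{equation}\label{eq:volume}
A_a(V_1)\le C_V,\qquad \omega(V_1\cap B(a,s))=\frac{A_a(V_1\cap B(a,s))}{1-s^2}\le\frac{C_Vs^2}{1-s^2}.
\end{equation}

\subsection{Limits of curves}
We use Bishop's compactness theorem in the following form \cite[Sections 15 and 16]{Chirka}. A sequence of curves $Y^k$ in $\bB$ with locally bounded areas has a subsequence that converges, in the sense of currents, to a locally finite sum $X=\sum m_j[X_j]$ of irreducible curves with positive integer multiplicities. The sum may be empty. The sets $Y^k$ then converge locally to $|X|=\bigcup X_j$.

Every point of $|X|$ has small neighbourhoods $D\times D'$, products of a disc and a ball in suitable orthonormal coordinates $(z_1,z')$, such that $|X|$ misses $\overline D\times\partial D'$. For any such product and all large $k$, the map $z_1:Y^k\cap(D\times D')\to D$ is a branched covering with as many sheets as $X$, counted with multiplicities.

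\begin{definition}
A \emph{Carleson family} is a set $\cV$ of varieties of dimension at most one which is invariant under $\Aut(\bB)$ and has bounded Carleson constants. A \emph{limit} of $\cV$ is a limit of curves $V^k_1$ with $V^k\in\cV$. We call $\cV$ \emph{multiplicity free} if in every limit all multiplicities equal $1$.
\end{definition}

By \eqref{eq:volume} and a diagonal argument, the limits of $\cV$ form a sequentially compact invariant set. Below, $C$ and $c$ are positive constants that depend only on the family under discussion and on the parameters $\eps$ and $\delta$. They never depend on $V$ or on $s$.

\section{Flatness and curvature of curves in the ball}\label{sec:geometry}

In this section we show that the curves in a multiplicity free family are flat outside a sparse union of small sets, and that their curvature has bounded potential at the flat points. We begin with two lemmas on limits.

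\begin{lemma}\label{lem:LEfree}
If the members of a Carleson family have the local extension property with common constants, then the family is multiplicity free.
\end{lemma}

\begin{proof}
Let $V^k_1\to X$, and move a given smooth point of $|X|$ to $0$. By Cartan's Theorem A there is a holomorphic map $\phi:\bB\to\bC^{d-1}$ that vanishes on $|X|$ and has rank $d-1$ at $0$. The supremum of $\|\phi\|$ on $V_1^k\cap R\bB$ tends to $0$. Apply the local extension property to the function that equals $\phi$ on $V^k_1$ and $0$ on $V^k_0$. We obtain holomorphic maps $\phi^k\to0$ on $r\bB$ such that $\phi-\phi^k$ vanishes on $V_1^k\cap r\bB$. By the implicit function theorem, $V^k_1$ has only one sheet in a fixed neighbourhood of $0$ when $k$ is large.
\end{proof}

Put $\pi_a(z)=\Pi_a^\perp z/(1-\langle z,a\rangle)$. The formula for $\Psi_a$ shows that
\begin{equation}\label{eq:pia}
A_a\ge\tau(a)|d\pi_a|^2 .
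\end{equation}

\begin{lemma}\label{lem:line}
Let $Y^k$ be curves through $0$ that converge to $X$. If $A_{a_k}(Y^k\cap\frac12\bB)/\tau(a_k)\to0$ for some $a_k\in\bB$, then $|X|$ coincides near $0$ with a complex line.
\end{lemma}

\begin{proof}
We may assume that $a_k\to a\in\overline\bB$ and $\Pi_{a_k}\to\Pi$. By \eqref{eq:pia}, the differential of $\Pi^\perp z/(1-\langle z,a\rangle)$ vanishes along $|X|\cap\frac12\bB$. Hence every branch of $|X|$ at $0$ lies in the range of $\Pi$.
\end{proof}

For the rest of this section and in the next one, $\cV$ is a multiplicity free Carleson family and $V\in\cV$.

\begin{definition}
Let $0<\eps\le\frac14$. A point $x\in V_1$ is \emph{$\eps$-flat} if, in suitable orthonormal coordinates, $\Psi_x(V_1)\cap\{|z_1|<\eps,\ \|z'\|<\eps\}$ is the graph of a holomorphic map $g_x:\eps\bD\to\bC^{d-1}$ with $g_x(0)=g_x'(0)=0$. We let $Z_\eps$ be the union of the balls $B(x,\eps)$ over all $x\in V_1$ that are not $\eps$-flat.
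\end{definition}

The Schwarz lemma gives $\|g_x(t)\|\le|t|^2/\eps$, so an $\eps$-flat point is $\eps'$-flat for every $\eps'<\eps$. If $V^k_1\to X$, then near a smooth point of $|X|$ the curves $V^k_1$ are single graphs that converge to $|X|$. This proves the following.

\begin{enumerate}
\item[(F)] If $V^k_1\to X$, $\eps_k\to0$, and $x_k\in V^k_1$ is not $\eps_k$-flat, then every cluster point of $(x_k)$ in $\bB$ is a singular point of $|X|$.
\end{enumerate}

\begin{lemma}\label{lem:small}
Given $\delta>0$, for all sufficiently small $\eps$ and all $V\in\cV$, every connected component of $Z_\eps$ has pseudohyperbolic diameter less than $\delta$.
\end{lemma}

\begin{proof}
Otherwise, after applying automorphisms, we find $\eps_k\to0$ and $V^k_1\to X$ such that the corresponding sets $Z_{\eps_k}$ meet every sphere $\{\|z\|=t\}$ with $t<\delta/3$. By (F), each of these spheres contains a singular point of $|X|$. But the singular points of a curve are isolated.
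\end{proof}

\begin{lemma}\label{lem:cost}
There is $\eps_0>0$ such that for all $V\in\cV$, $x\in V_1$ and $a\in\bB$,
\[
A_a\big(V_1\cap B(x,\tfrac12)\big)\ge
\begin{cases}
c\,\tau_a(x)\|g_x''(0)\|^2&\text{if $x$ is $\eps_0$-flat},\\
c\,\tau_a(x)&\text{otherwise}.
\end{cases}
\]
\end{lemma}

\begin{proof}
By invariance we may assume that $x=0$, so that $\tau_a(x)=\tau(a)$. If the second estimate failed with $\eps_0=c=1/k$ for all large $k$, then Lemma \ref{lem:line} would contradict (F). This fixes $\eps_0$.

Suppose that $0$ is $\eps_0$-flat. Put $z(t)=(t,g_0(t))$, and let $\beta^2$ be the integral of $|d\pi_a|^2$ over this graph. By Cauchy's estimates, the first two derivatives of $\pi_a(z(t))$ at $0$ have norm at most $C\beta$. The same is then true for $\Pi_a^\perp z(t)=(1-\langle z(t),a\rangle)\pi_a(z(t))$. Since $\Pi_a$ has rank one and $\|\ddot z(0)\|\le2/\eps_0$,
\[
\|g_0''(0)\|=\|\dot z(0)\wedge\ddot z(0)\|\le\|\Pi_a^\perp\dot z(0)\|\,\|\ddot z(0)\|+\|\Pi_a^\perp\ddot z(0)\|\le C\beta .
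\]
Now apply \eqref{eq:pia}.
\end{proof}

In a local coordinate write $\tau^2\omega=\Lambda|dt|^2$, so that $\Lambda=\|\dot z\|^2-\|z\wedge\dot z\|^2$. The distribution $\Delta\log\Lambda$ does not depend on the coordinate, and it is invariant under $\Aut(\bB)$ because $\tau_a=|\hat k_a|^2\tau$. On the graph of $g_x$ we have $\Lambda=1+\|g_x'(t)\|^2+O(|t|^4)$. Hence $\Delta\log\Lambda=\|g_x''(0)\|^2\omega$ at every smooth point $x$. At a zero of $dz$ of order $n$, $\Lambda$ is $|t|^{2n}$ times a smooth positive function, so $\Delta\log\Lambda$ has an atom of mass $n$.

Let $\fc$ be the conductor divisor. This is the least effective divisor on $\Sigma$ such that local holomorphic functions on $\Sigma$ which vanish on $\fc$ descend to holomorphic functions on $V_1$. It lies over the singular points. We regard divisors as measures, and define the \emph{curvature} of $V_1$ to be the positive measure
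\[
\kappa=\Delta\log\Lambda+\fc .
\]

\begin{lemma}\label{lem:mass}
$\kappa(B(a,\frac12))\le C$ for all $V\in\cV$ and $a\in\bB$.
\end{lemma}

\begin{proof}
By invariance and compactness it suffices to show that if $V_1^k\to X$, then every point of $|X|$ has a neighbourhood in which the curvatures have bounded mass. Take a neighbourhood $D\times D'$ as in Section \ref{sec:pre}. Since $X$ has no multiple components, we may choose the coordinate $z_2$, and then shrink $D$, so that the sheets of $X$ have distinct values of $z_2$ over each point of $\partial D$.

For large $k$ let $P_k(z_1,w)=\prod_y(w-z_2(y))$, where $y$ runs over the fibre of $V^k_1\cap(D\times D')$ above $z_1$. Let $J=\partial_wP_k(z_1,z_2)$, viewed as a function on the normalization. The number of zeros of $J$ equals the number of zeros in $D$ of the discriminant of $P_k$, which is bounded in $k$ by Hurwitz's theorem. Lagrange's formula
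\[
Jf=\sum_yf(y)\frac{P_k(z_1,w)}{w-z_2(y)}\bigg|_{w=z_2}
\]
shows that $\fc\le\dv J$. At a zero of $dz_1$ of order $n$, at least $n$ factors of $J$ vanish, so also $\dv dz_1\le\dv J$. Finally, $\Delta\log\Lambda-\dv dz_1=\Delta\log(\Lambda/|\dot z_1|^2)$. The integral of this is the flux of $\log(\Lambda/|\dot z_1|^2)$ through the boundary. It is bounded in $k$, because near $\partial D$ the sheets of $V^k_1$ converge to those of $X$ with all derivatives.
\end{proof}

\begin{proposition}\label{prop:potential}
Fix $\eps\le\eps_0$.
\begin{enumerate}
\item The solution $v\ge0$ of $\Delta v=-\kappa$ on $\Sigma_s$ with zero boundary values satisfies $v\le C$ at all $\eps$-flat points.
\item There is a smooth subharmonic function $\psi_0$ on $\overline{\Sigma_s}$ such that $|\psi_0|\le C$, and $\Delta\psi_0\ge\omega$ on $Z_\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\{x_i\}$ be a maximal $\frac18$-separated set of points that are not $\eps_0$-flat. The balls $B(x_i,\frac12)$ have bounded overlap, and their union $\Omega$ contains the closure of $Z_\eps$ in $\bB$. Lemma \ref{lem:cost} and \eqref{eq:volume} give $\sum_i\tau_a(x_i)\le C$. By Lemma \ref{lem:mass} and \eqref{eq:volume} it follows that $\int_\Omega\tau_a\,d(\kappa+\omega)\le C$. Outside $\Omega$ all points are $\eps_0$-flat, so Lemma \ref{lem:cost}, Fubini's theorem and \eqref{eq:volume} give
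\[
\int_{\Sigma\setminus\Omega}\tau_a\,d\kappa\le C\int_\Sigma A_a\big(V_1\cap B(x,\tfrac12)\big)\,d\omega(x)\le CA_a(V_1)\le C .
\]

The Green function of $\Sigma_s$ with pole at $a$ is at most the positive superharmonic function $-\log\|\Psi_a\|^2$. Outside $B(a,\eps/2)$ this function is at most $C\tau_a$. Its integral over $B(a,\eps/2)$ with respect to $\omega$ is bounded, by \eqref{eq:volume}. If $a$ is $\eps$-flat, then $\kappa\le C\omega$ on $B(a,\eps/2)$ by Cauchy's estimates for $g_a$. This proves (1). For (2), let $-\psi_0$ be the Green potential of $\chi\omega$, where $\chi$ is smooth and $1_{Z_\eps}\le\chi\le1_\Omega$.
\end{proof}

\section{Division in the Hardy space of a curve}\label{sec:division}

The goal of this section is Proposition \ref{prop:division}. Suppose that $U$ is locally the squared norm of a holomorphic vector valued function, and that $\psi$ is smooth and subharmonic with $|\psi|\le1$. Then $\Delta(Ue^\psi)\ge Ue^\psi\Delta\psi$. Applying \eqref{eq:LP} to $U$ and to $Ue^\psi$ we obtain Uchiyama's inequality
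\begin{equation}\label{eq:uchiyama}
\int_{\Sigma_s}(UA+q_s\Delta U+q_sU\Delta\psi)\le C\int U\,d\sigma_s .
\end{equation}

\begin{lemma}\label{lem:dbar}
Fix $\eps\le\eps_0$. Let $\alpha_0$ and $\theta$ be smooth $\bC^N$-valued $(0,1)$-forms on $\overline{\Sigma_s}$ whose supports consist of $\eps$-flat points. Assume that
\[
|\theta|^2\le\omega\quad\text{and}\quad|\theta|^2+|\partial\theta|\le\Delta\psi
\]
for a smooth function $\psi$ with $|\psi|\le1$. Let $f$ be holomorphic on $\Sigma$. Then the equation $\dbar u=\alpha_0+f\theta$ has a smooth solution that vanishes on $\fc$ and satisfies
\[
\int\|u\|^2d\sigma_s\le Cb^2,\qquad\text{where }\ b^2=\int_{\Sigma_s}|\alpha_0|^2+\int|f|^2d\sigma_s .
\]
The constant does not depend on $N$.
\end{lemma}

\begin{proof}
Since $\Sigma$ is open, there is a smooth solution $u_0$ that vanishes on $\fc$. We must bound its distance in $L^2(\sigma_s)$ from the holomorphic functions on $\overline{\Sigma_s}$ that vanish on $\fc$. By the F.~and M.~Riesz theorem for bordered surfaces \cite{Royden}, the annihilator of these functions under the bilinear pairing is the closure of the set of quotients $\eta/\partial\tau$, where $\eta$ is a meromorphic differential on $\overline{\Sigma_s}$ with poles bounded by $\fc$. (Multiplication by a function with divisor $\fc$ reduces this to the case $\fc=0$.) By Stokes' theorem it therefore suffices to prove that
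\begin{equation}\label{eq:dual}
\Big|\int_{\Sigma_s}(\alpha_0+f\theta)\wedge\eta\Big|\le Cb\qquad\text{whenever }\int\|\eta/\partial\tau\|^2d\sigma_s\le1 .
\end{equation}

Let $v$ be as in Proposition \ref{prop:potential}. By the definition of $\kappa$, we have locally $e^{-v}=|H|^2\Lambda$, where $H$ is holomorphic with divisor $\fc$. In particular $e^{-v}$ is smooth, $e^{-v}\le1$, and $\Delta e^{-v}\ge e^{-v}|\partial v|^2$. Write $\eta=\eta_1dt$ and $F=H\eta_1$. Then $F$ is holomorphic, and
\[
U:=\frac{e^{-v}|\eta|^2}{\tau^2\omega}=\|F\|^2 .
\]
On $\partial\Sigma_s$ we have $U\le\|\eta/\partial\tau\|^2$ by \eqref{eq:metric}. Hence \eqref{eq:uchiyama} gives
\begin{equation}\label{eq:two}
\begin{split}
\int_{\Sigma_s}\left(UA+q_s\Delta U+q_sU\Delta\psi+q_sU\Delta e^{-v}\right)&\le C,\\
\int_{\Sigma_s}\left(|f|^2A+q_s|df|^2+q_s|f|^2\Delta\psi\right)&\le Cb^2 .
\end{split}
\end{equation}

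The pointwise estimates that follow are made on the supports of $\alpha_0$ and $\theta$, where $v\le C$. There $|\eta|^2\le CU\tau^2\omega\le CUA$, so the contribution of $\alpha_0$ to \eqref{eq:dual} is at most $Cb$. For the other term we use \eqref{eq:metric} to write
\[
\eta=\frac A{\tau\omega}\,\eta+m\,\partial\tau,\qquad m=\frac{\eta_1\tau_{\bar t}}\Lambda=e^vF\overline H\tau_{\bar t}.
\]
Since $|\theta|^2\le\omega$, the first summand contributes at most $C\int|f|\sqrt U A\le Cb$. Next,
\[
m_t=e^v\overline H\left((\dot F+v_tF)\tau_{\bar t}-F\|\dot z\|^2\right),
\]
while $|H|^2|\tau_{\bar t}|^2\le1$ and $|H|^2\|\dot z\|^2\le1/\tau$ by \eqref{eq:metric}. Therefore
\[
\|m\|^2\le CU,\qquad|\partial m|^2\le C\left(\Delta U+U\Delta e^{-v}+UA/\tau\right).
\]
As $\partial\tau=\partial q_s$ and $q_s$ vanishes on the boundary, Stokes' theorem shows that the second summand contributes
\[
\Big|\int_{\Sigma_s}q_s\,\partial(fm\cdot\theta)\Big|\le C\int_{\Sigma_s}q_s\left(|f|\,|\theta|\,|\partial m|+\sqrt U\,|\theta|\,|df|+|f|\sqrt U\,|\partial\theta|\right).
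\]
This is at most $Cb$, by the Cauchy--Schwarz inequality, \eqref{eq:two} and the inequality $q_s\le\tau$.
\end{proof}

To apply the lemma we need to make functions locally constant near the points that are not flat. Given $\eps$, invariant mollification yields a smooth function $\chi:\bB\to[0,1]$ which is supported in $Z_\eps$, equals $1$ within distance $\eps/4$ of the points that are not $\eps$-flat, and satisfies $|\partial\chi|^2+|\Delta\chi|\le C\omega$ on $\Sigma$. Choose a point $p\in V_1$ in each component of $Z_\eps$. For a function $u$ on $V_1$ define
\[
u^\flat=u+\chi\cdot(u(p)-u)
\]
on the component that contains $p$, and $u^\flat=u$ outside $Z_\eps$. If $u$ is smooth on $\Sigma$, then so is $u^\flat$, and the support of $du^\flat$ consists of $\eps$-flat points.

We shall also use the following weak form of the local extension property.

\begin{enumerate}
\item[(W)] There are $r\in(0,1)$ and $M$ such that for every $V\in\cV$, every $f\in H^\infty(V)$ agrees on $V\cap r\bB$ with a holomorphic function on $r\bB$ that is bounded by $M\|f\|_\infty$.
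\end{enumerate}

\begin{proposition}\label{prop:division}
Suppose that $\cV$ satisfies \textup{(W)}, and let $V\in\cV$.
\begin{enumerate}
\item Let $g$ be a holomorphic row on $V$ with $0<2\delta\le\|g\|\le1$. Every $f\in H^2(V)$ can be written as $f=gF$, where $F\in H^2(V)\otimes\ell^2$ and $\|F\|\le C\|f\|$.
\item If $0\in V$, $f\in H^\infty(V)$ and $f(0)=0$, then $f=\sum z_jF_j$, where $F_j\in H^2(V)$ and $\|F_j\|\le C\|f\|_\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat the two cases together. In case (2) put $g=z$ and $\delta=r/8$. By (W) and Cauchy's estimates we have $f=gF^0$ on $V\cap\frac r2\bB$, where $F^0$ is holomorphic and bounded by $C\|f\|_\infty$. Fix a smooth cutoff function $\zeta$ that equals $1$ on $\frac r4\bB$ and vanishes outside $\frac r3\bB$. In case (1) put $\zeta=0$ and $F^0=0$. On $V_0$ we take $F=\zeta F^0+(1-\zeta)fg^*/\|g\|^2$.

It remains to solve $gF=f$ on $V_1\cap s\bB$, for $s$ near $1$, with the required bound for $\int\|F\|^2d\sigma_s$. A normal families argument and \eqref{eq:LP} then finish the proof. In case (1) we keep only finitely many entries of $g$, so many that $\|g\|>\delta$ on $\overline{\Sigma_s}$.

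By (W), invariance and the Schwarz lemma, $g$ is Lipschitz on $V$ for the pseudohyperbolic metric, with constant $C$. In particular $|dg|^2\le C\omega$. By Lemma \ref{lem:small} we can fix $\eps\le\eps_0$ so that $g$ oscillates by at most $\delta/2$ on the part of $V_1$ in each component of $Z_\eps$. Then $\|g^\flat-g\|\le\delta/2$, the support of $\zeta^\flat$ lies in $\frac r2\bB$, and $\|g\|>\delta$ on the support of $1-\zeta^\flat$. Define
\[
\varphi=\frac{(g^\flat)^*}{g(g^\flat)^*}\quad\text{where }\|g\|>\delta,\qquad\xi=\zeta^\flat F^0+(1-\zeta^\flat)f\varphi .
\]
The denominator has modulus at least $\delta^2/2$. We have $g\xi=f$, and $\xi$ is holomorphic on $V_1$ near the points that are not $\eps$-flat.

The antisymmetric matrix $\alpha_{jk}=\varphi_k\dbar\xi_j-\varphi_j\dbar\xi_k$, extended by zero, satisfies $\sum_kg_k\alpha_{jk}=\dbar\xi_j$. It equals $\alpha_0+f\theta$, where
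\[
(\alpha_0)_{jk}=(\varphi_kF^0_j-\varphi_jF^0_k)\,\dbar\zeta^\flat,\qquad\theta_{jk}=(1-\zeta^\flat)(\varphi_k\dbar\varphi_j-\varphi_j\dbar\varphi_k).
\]
Put $\nu=|dg|^2+1_{Z_\eps}\omega$. The estimate $|\partial w|^2+|\dbar w|^2+|\Delta w|\le C\nu$ holds for $w=g$, $g^\flat$ and $\zeta^\flat$, and by the chain rule it holds for $w=\varphi$. So in the Hilbert--Schmidt norm
\[
|\theta|^2+|\partial\theta|\le C\nu,\qquad\nu\le C\omega,\qquad\nu\le\Delta(\|g\|^2+\psi_0),
\]
with $\psi_0$ from Proposition \ref{prop:potential}. In case (1) we have $\alpha_0=0$, and in case (2) we have $\int|\alpha_0|^2\le C\|f\|_\infty^2$ by \eqref{eq:volume}.

After moving a constant factor from $\theta$ to $f$, Lemma \ref{lem:dbar} gives a solution of $\dbar u=\alpha$, which we may take to be antisymmetric. Put $F_j=\xi_j-\sum_kg_ku_{jk}$. Then $F$ is holomorphic on $\Sigma_s$, it satisfies $gF=f$, and it obeys the required bound. It descends to $V_1\cap s\bB$ because $u$ vanishes on $\fc$.
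\end{proof}

\section{Structure of spaces and algebras versus geometry of varieties}\label{sec:main}

We now tie the geometry of $V$ to $\cH_V$ and $\cM_V$. We first pass from the geometry to the Hilbert space.

\begin{proposition}\label{prop:extension}
Let $\cV$ be a multiplicity free Carleson family that satisfies \textup{(W)}, and let $V\in\cV$. Then every $f\in H^2(V)$ extends to a function in $H^2_d$ of norm at most $C\|f\|$.
\end{proposition}

\begin{proof}
\emph{Step 1: a model for $H^2(V)$.} Let $S$ be the reproducing kernel of $H^2(V)$. The row $z$ is a contractive multiplier of this space, so
\[
S(x,y)=k(x,y)\,e(x)e(y)^*
\]
for some row valued function $e=(e_1,e_2,\dots)$ on $V$. The map $Q:H^2_d\otimes\ell^2\to H^2(V)$ given by $Qh=eh|_V$ is a coisometry. In particular $e$ is holomorphic. The Carleson condition says that $k\le CS$ as kernels on $V$. Together with Lemma \ref{lem:invariance} this gives $c\le\|e\|\le1$. By (M1) there is a contractive multiplier $\Theta$ such that $M_\Theta M_\Theta^*=I-Q^*Q$ is the projection onto $\ker Q$.

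\emph{Step 2: the singular values of $\Theta$.} Fix $x\in V$, and put $G=\Theta(x)\Theta(x)^*$ and $u=e(x)^*/\|e(x)\|$. We claim that
\begin{equation}\label{eq:G}
Gu=0,\qquad\tr(I-G)\le C,\qquad G\ge c\,(I-uu^*).
\end{equation}
For $w\in\ell^2$, the number $\langle Gw,w\rangle$ is the squared norm of the projection of $\hat k_x\otimes w$ onto $\ker Q$. The vector $k(\cdot,x)\otimes e(x)^*=Q^*S(\cdot,x)$ is orthogonal to $\ker Q$, so $Gu=0$. Also
\[
\tr(I-G)=\sum_i\|e_i\hat k_x\|^2_{H^2(V)}\le\|\hat k_x\|^2_{H^2(V)}\le C .
\]
Now let $w$ be a unit vector orthogonal to $u$. The function $ew$ is bounded by $1$ and vanishes at $x$. By Proposition \ref{prop:division}(2) for $\Psi_xV$ and Lemma \ref{lem:invariance}, we can write $\hat k_x\,ew=\sum_j(\Psi_x)_jF_j$ with $\|F_j\|_{H^2(V)}\le C$. The vector
\[
h=\hat k_x\otimes w-\sum_j(\Psi_x)_j\,Q^*F_j
\]
lies in $\ker Q$ and has norm at most $C$. Since $\Psi_x(x)=0$, it satisfies $\langle h,\hat k_x\otimes w\rangle=1$. Hence $\langle Gw,w\rangle\ge c$, and \eqref{eq:G} is proved.

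\emph{Step 3: the cofactor multiplier.} Let $\Theta_n$ consist of the first $n$ rows of $\Theta$. The tensor power $\Theta_n^{\otimes(n-1)}$ is a product of contractive multipliers of the form $I\otimes\Theta_n\otimes I$. Restricting it to antisymmetric tensors, we see that $\Xi_n=\bigwedge^{n-1}\Theta_n$ is a contractive multiplier. Under the usual identification of $\bigwedge^{n-1}\bC^n$ with $\bC^n\subset\ell^2$,
\[
\Xi_n(x)\Xi_n(y)^*=\adj\big(\Theta_n(x)\Theta_n(y)^*\big)^T ,
\]
where $\adj$ denotes the adjugate. Let $L$ be a cluster point of these kernels in the pointwise weak operator topology. Both $L$ and $(I-L)k$ are positive kernels. Hence $L(x,y)=\Xi(x)\Xi(y)^*$ for a contractive multiplier $\Xi$ of $H^2_d\otimes\ell^2$.

Let us compute $L(x,x)$ for $x\in V$. Let $G_n$ be the compression of $G$ to $\bC^n$, let $\lambda_1\le\dots\le\lambda_n\le1$ be its eigenvalues, and let $u_n$ be a unit eigenvector for $\lambda_1$. By \eqref{eq:G} we have $\lambda_2\ge c$ and $\sum(1-\lambda_j)\le C$, so that $\lambda_2\cdots\lambda_n\ge e^{-C/c}$. Again by \eqref{eq:G}, $\lambda_1\to0$ and $u_nu_n^*\to uu^*$ as $n\to\infty$. Since
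\[
\|\adj G_n-\lambda_2\cdots\lambda_n\,u_nu_n^*\|\le\lambda_1,
\]
it follows that $L(x,x)=\lambda\,(uu^*)^T$ for some $\lambda\in[e^{-C/c},1]$. Thus the range of $\Xi(x)$ is spanned by $e(x)^T$, and
\begin{equation}\label{eq:rankone}
\Xi=e^T\gamma\quad\text{on }V
\end{equation}
for a row $\gamma$ with $c\le\|\gamma\|\le C$. Where $e_i\ne0$, $\gamma$ is the $i$th row of $\Xi$ divided by $e_i$, so $\gamma$ is holomorphic on $V$.

\emph{Step 4: the extension.} Proposition \ref{prop:division}(1) gives the inequality $S(x,y)\le C\gamma(x)\gamma(y)^*S(x,y)$ between kernels. Since $k\le CS$, the kernel
\[
\big(C\,e(x)e(y)^*\,\gamma(x)\gamma(y)^*-1\big)k(x,y)
\]
is positive on $V$. By (M2) there are column multipliers $\psi_1,\psi_2,\dots$ of $H^2_d$ such that
\[
\sum_j\|\psi_jh\|^2\le C\|h\|^2\quad(h\in H^2_d),\qquad\sum_je_j\,\gamma\psi_j=1\quad\text{on }V .
\]
Let $W_{ij}$ be the $i$th entry of $\Xi\psi_j$. As $\Xi$ is contractive, the doubly indexed family $(W_{ij})$ is a column multiplier of norm at most $C$. By (M3) it is a row multiplier of norm at most $C$. By \eqref{eq:rankone}, $W_{ij}=e_i\,\gamma\psi_j$ on $V$.

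Given $f\in H^2(V)$, let $h_{ij}\in H^2_d$ be the $i$th entry of $Q^*(e_jf)$. Then $\sum_{i,j}\|h_{ij}\|^2=\sum_j\|e_jf\|^2\le\|f\|^2$. So $\tilde f=\sum_{i,j}W_{ij}h_{ij}$ belongs to $H^2_d$ and has norm at most $C\|f\|$. On $V$,
\[
\tilde f=\sum_j\gamma\psi_j\sum_ie_ih_{ij}=\sum_j(\gamma\psi_j)\,e_jf=f .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:local}
Under the assumptions of Proposition \ref{prop:extension}, the members of $\cV$ have the local extension property with common constants and $R=\frac12$.
\end{proposition}

\begin{proof}
By invariance we only need to consider balls centred at $0$. It suffices to show that every sequence in $\cV$ has a subsequence that admits common constants there. So assume that $V^k_1\to X$ and that the sets $V^k_0\cap\frac12\bB$, which have bounded cardinality, converge. Choose a linear functional $\ell$ that does not vanish identically on any branch of $|X|$ at $0$. For some $t<\frac18$ and all large $k$ we then have $|\ell|\ge c$ on $V^k\cap\{t\le\|z\|\le4t\}$. In this proof the constants may depend on the sequence, but not on $k$. Write $V=V^k$ and $O=V\cap4t\bB$.

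Let $\zeta$ be a smooth cutoff function that equals $1$ on $2t\bB$ and vanishes outside $3t\bB$. By Lemma \ref{lem:small} we can fix $\eps$ so that $\zeta^\flat$ equals $1$ on $\frac32t\bB$ and vanishes outside $\frac72t\bB$. Given $f\in H^\infty(O)$, use Lemma \ref{lem:dbar} with $\theta=0$ to solve $\dbar u=f\,\dbar\zeta^\flat/\ell$ on $\Sigma_s$. On $V_0$ put $\zeta^\flat=\zeta$ and $u=0$. The functions
\[
F=\zeta^\flat f-\ell u,\qquad f_1=(1-\zeta^\flat)f/\ell+u
\]
are holomorphic on $V\cap s\bB$ and on $O$, respectively, and $f=F+\ell f_1$. The supremum of $|f_1|$ on $O$ equals its supremum on $O\setminus t\bB$, by the maximum principle and because $f_1=0$ on $V_0\cap t\bB$. Letting $s\to1$ along a subsequence and using Lemma \ref{lem:invariance}, we obtain
\[
f=F+\ell f_1\ \text{ on }O,\qquad\|F\|_{H^2(V)}+\|f_1\|_{H^\infty(O)}\le C\|f\|_{H^\infty(O)} .
\]
Iteration gives $f=\sum_{n\ge0}\ell^nF_n$ on $O\cap\{|\ell|<1/(2C)\}$, where $\|F_n\|_{H^2(V)}\le C^{n+1}\|f\|_\infty$. Extend each $F_n$ by Proposition \ref{prop:extension}. The series then converges, with a uniform bound, on a fixed ball $r\bB$.
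\end{proof}

Our next task is to recover the geometry from the algebra. Let $P_V$ be the projection of $H^2_d$ onto the closed span of the kernel functions at the points of $V$, so that $\|P_Vh\|$ is the norm of $h|_V$ in $\cH_V$. We shall only use von Neumann's inequality up to a constant:
\begin{equation}\label{eq:vN}
\|P_V(ph)\|\le M\sup_\bB|p|\cdot\|h\|\qquad(p\in\cM_d,\ h\in H^2_d).
\end{equation}
This condition is invariant under $\Aut(\bB)$ and passes to subsets of $V$.

\begin{proposition}\label{prop:converse}
Fix $M$. Every variety $V$ that satisfies \eqref{eq:vN} has dimension at most one, and the curves $V_1$ that arise in this way form a multiplicity free Carleson family.
\end{proposition}

\begin{proof}
\emph{Step 1: the dimension.} Let $E_n$ be the projection of $H^2_d$ onto the homogeneous polynomials of degree $n$, and let $N_n$ be its rank. Ryll and Wojtaszczyk \cite{RW} constructed homogeneous polynomials $p_n$ of degree $n$ with $|p_n|\le1$ on $\bB$ and $\int_{\partial\bB}|p_n|^2\ge c$. By Schur's lemma, the average of the rank one operators $(p_n\circ U)(p_n\circ U)^*$ over the unitary group is $(\|p_n\|^2/N_n)E_n$, and $\|p_n\|^2/N_n=\int_{\partial\bB}|p_n|^2$. So \eqref{eq:vN} implies that
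\begin{equation}\label{eq:trace}
\tr(P_VM_hE_nM_h^*)\le C\|h\|^2
\end{equation}
for all $n$ and all polynomials $h$.

Suppose that $0\in V$, and let $\mathfrak m$ be the maximal ideal of the local ring $\mathcal O_{V,0}$. The polynomials of degree less than $n$ that are orthogonal to the Taylor series of all germs vanishing on $V$ form a space of dimension $\dim\mathcal O_{V,0}/\mathfrak m^n$. This space lies in the range of $P_V$. Hence $\dim\mathcal O_{V,0}/\mathfrak m^n\le\sum_{j<n}\tr(P_VE_j)\le Cn$, and by the Hilbert--Samuel theorem $V$ has dimension at most one at $0$. By invariance, $\dim V\le1$.

\emph{Step 2: local area.} We claim that $\omega(V_1\cap B(a,\frac12))\le C$. By invariance it suffices to show that every sequence $V^k$ satisfying \eqref{eq:vN} has a subsequence with locally bounded areas. Assume that $P_{V^k}\to P$ in the weak operator topology, and let $Y$ be the common zero set of the functions in $(I-P)H^2_d$. Then $P$ fixes the kernel functions at the points of $Y$, so $P_Y\le P$. Thus $Y$ satisfies \eqref{eq:vN}, and $\dim Y\le1$.

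Given $x\in\bB$, we can therefore choose $d-1$ functions $\phi_i=(I-P)h_i$ whose common zero set has dimension at most one at $x$. The functions $\phi_i^k=(I-P_{V^k})h_i$ vanish on $V^k$ and converge to $\phi_i$ locally uniformly. For a generic linear functional $\ell$, the map $(\phi_1,\dots,\phi_{d-1},\ell-\ell(x))$ has no zeros in a punctured neighbourhood of $x$. By Rouch\'e's theorem there are a neighbourhood $O$ of $x$ and a number $N$ such that, for large $k$, $\ell$ takes each value at most $N$ times on $V^k\cap O$. Hence $\int_{V^k_1\cap O}|d\ell|^2$ is bounded in $k$. Using $d$ independent functionals we obtain the claim.

\emph{Step 3: the Carleson condition.} Put $\xi_z=k(\cdot,z)^d=\sum_nN_n\langle\cdot,z\rangle^n$. The average of $\xi_z\xi_z^*$ over the sphere $\{\|z\|=s\}$ is $\sum_nN_ns^{2n}E_n$. By \eqref{eq:trace}, the average of $\|P_V(h\xi_z)\|^2$ over this sphere is at most $C(1-s^2)^{-d}\|h\|^2$. On the other hand, for $x\in V\cap B(z,\frac12)$,
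\[
\|P_V(h\xi_z)\|^2\ge\tau(x)|h(x)\xi_z(x)|^2\ge c\,\tau(z)^{-2d}\tau(x)|h(x)|^2 .
\]
By Step 2 it follows that
\[
\int_{V_1\cap B(z,1/2)}|h|^2\tau\omega\le C\tau(z)^{2d}\|P_V(h\xi_z)\|^2 .
\]
For small $t$, integrate this over $\{t/3<\tau(z)<6t\}$ with respect to the invariant volume, whose density is $\tau^{-d-1}$. By Fubini's theorem,
\[
\int_{V_1\cap\{t<\tau<2t\}}|h|^2\tau\omega\le C\|h\|^2 .
\]
By \eqref{eq:metric} we have $\tau\omega\ge|\partial\tau|^2/\tau$, and $|\partial\tau|^2=d\sigma_s\,d(s^2)$ by the coarea formula. Since $\int|h|^2d\sigma_s$ increases with $s$, we conclude that $\int|h|^2d\sigma_s\le C\|h\|^2$ for all $s$. So the curves $V_1$ form a Carleson family.

\emph{Step 4: multiplicities.} Suppose that some limit $X$ satisfies $X\ge2[Y]$ for an irreducible curve $Y$. The bounds \eqref{eq:volume} pass to $Y$, so $\int_YA(Y\cap B(y,\frac12))\,d\omega(y)<\infty$ by Fubini's theorem. On the other hand,
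\[
\int_Y\tau\omega\ge\int_0^1\frac{A(Y\cap s\bB)}{1-s^2}\,d(s^2)=\infty .
\]
Hence there are $y_j\in Y$ with $A(Y\cap B(y_j,\frac12))/\tau(y_j)\to0$. Apply Lemma \ref{lem:line} to a subsequence of $\Psi_{y_j}Y$, with $a_j=y_j$. It shows that a limit of $\Psi_{y_j}X$, which is again a limit of the family, contains a linear disc with multiplicity at least two.

We may thus assume that $V^k_1\to X\ge2[\{z'=0\}]$ and that $P_{V^k}\to P$ weakly. For $2\le i\le d$, $n\ge0$ and $t\in\bD$ define the unit vectors
\[
e_{i,n}=\sqrt{n+1}\,z_iz_1^n,\qquad b_{i,t}=\frac{(1-|t|^2)z_i}{(1-z_1\bar t)^2}=(1-|t|^2)\sum_n\sqrt{n+1}\,\bar t^{\,n}e_{i,n}.
\]
For all but countably many $t$, the point $(t,0)$ is a smooth point of $|X|$. Then $V^k$ contains pairs of distinct points with equal first coordinates that converge to $(t,0)$. Along a subsequence, the normalized differences of their kernel functions converge in norm to a unit vector in the span of $b_{2,t},\dots,b_{d,t}$. This vector is fixed by $P$, so $\sum_i\langle Pb_{i,t},b_{i,t}\rangle\ge1$. Averaging over the argument of $t$ gives
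\[
(1-|t|^2)^2\sum_n(n+1)|t|^{2n}\mu_n\ge1,\qquad\text{where }\mu_n=\sum_i\langle Pe_{i,n},e_{i,n}\rangle .
\]
Thus $\limsup\mu_n\ge1$, and we can choose $n_j\ge1$ with $n_{j+1}\ge2n_j$ and $\mu_{n_j}\ge\frac12$. The polynomials $p_i=\sum_{j\le J}\pm e_{i,n_j}$ satisfy
\[
|p_i(z)|\le(1-|z_1|^2)^{1/2}\sum_j\sqrt{n_j+1}\,|z_1|^{n_j}\le C
\]
on $\bB$, for all $J$ and all signs. By \eqref{eq:vN},\[
\sum_i\langle Pp_i,p_i\rangle\le C .
\]
The average of the left hand side over the signs is at least $J/2$, which is impossible for large $J$.
\end{proof}

We can now collect the results. Following \cite{OPS}, we write $\delta_{RK}$ for the infimum of $\|T\|\|T^{-1}\|$ over the isomorphisms $T$ that carry kernel functions to multiples of kernel functions. We write $\delta_M$ for the infimum of $\|\varphi\|_{cb}\|\varphi^{-1}\|_{cb}$ over the isomorphisms $\varphi$ that are given by composition with a bijection.

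\begin{theorem}\label{thm:main}
For every variety $V\subseteq\bB_d$ the following statements are equivalent.
\begin{enumerate}
\item $\cM_V=H^\infty(V)$.
\item $\dim V\le1$, and $\cH_V=H^2(V)$ with equivalent norms.
\item $\dim V\le1$, $V$ is Carleson, and $V$ has the local extension property.
\end{enumerate}
The constants in each statement can be chosen to depend only on $d$ and on the constants in any other one. In particular, $\delta_{RK}(\cH_V,H^2(V))$ and $\delta_M(\cM_V,H^\infty(V))$ are bounded in terms of $d$ and the constants in \textup{(3)}.
\end{theorem}

\begin{proof}
$(3)\Rightarrow(2)$. The varieties that satisfy (3) with given constants form a Carleson family that satisfies (W). It is multiplicity free by Lemma \ref{lem:LEfree}. The Carleson condition gives $\cH_V\subseteq H^2(V)$, and Proposition \ref{prop:extension} gives the reverse inclusion, both with uniform bounds.

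$(2)\Rightarrow(1)$. A bounded holomorphic matrix valued function multiplies $H^2(V)$ with norm at most its supremum. So $\cM_V=H^\infty(V)$, and the identity map is a complete isomorphism.

$(1)\Rightarrow(3)$. By the open mapping theorem there is $M$ such that every $f\in H^\infty(V)$ extends to a multiplier of norm at most $M\|f\|_\infty$. Let $\cV$ be the invariant family of all varieties with this property. It satisfies (W), and its members satisfy \eqref{eq:vN}. For $V\in\cV$ the set $V_0$ is an interpolating sequence with constant $M$, so $\sum_{x\in V_0}\tau(x)|h(x)|^2\le C\|h\|^2$ \cite[Chapter 9]{AM}. Together with Proposition \ref{prop:converse}, this shows that $\cV$ is a multiplicity free Carleson family. Proposition \ref{prop:local} completes the proof.
\end{proof}

\begin{corollary}\label{cor:iso}
Let $V$ satisfy condition \textup{(3)} of Theorem \ref{thm:main}, and let $W$ be any variety in a ball of finite dimension. A bijection $G:W\to V$ induces an isomorphism of $\cM_V$ onto $\cM_W$ if and only if $G$ is biholomorphic and $W$ satisfies \textup{(3)}. In that case the isomorphism is complete, and $\delta_M(\cM_V,\cM_W)$ is bounded in terms of the dimensions of the balls and the constants in \textup{(3)}.
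\end{corollary}

\begin{proof}
A biholomorphism induces a complete isometry of $H^\infty(V)$ onto $H^\infty(W)$, so the condition is sufficient and the bound follows. Conversely, if $G$ induces an isomorphism, then the coordinates of $G$ and of $G^{-1}$ are multipliers, so $G$ is biholomorphic. Hence $\cM_W=H^\infty(V)\circ G=H^\infty(W)$, and $W$ satisfies (3).
\end{proof}

\begin{corollary}\label{cor:plane}
Let $V$ be a curve in $\bB_2$ without isolated points. The following statements are equivalent.
\begin{enumerate}
\item $\cM_V=H^\infty(V)$.
\item Von Neumann's inequality \eqref{eq:vN} holds for some $M$.
\item $V$ is Carleson, and no limit of the curves $\Phi(V)$, $\Phi\in\Aut(\bB_2)$, has a multiple component.
\end{enumerate}
\end{corollary}

\begin{proof}
$(1)\Rightarrow(2)$ is clear, and $(2)\Rightarrow(3)$ follows from Proposition \ref{prop:converse}. Assume (3). It suffices to prove local extension at $0$, with common constants, for a sequence of translates $V^k\to X$ with $0\in|X|$. Choose $D\times D'\Subset\frac12\bB$ as in the proof of Lemma \ref{lem:mass}, and let $m$ be the number of sheets. By Cartan's Theorem B and Weierstrass division, every $f\in H^\infty(V^k\cap\frac12\bB)$ agrees on $V^k\cap(D\times D')$ with a function $\sum_{j<m}a_j(z_1)z_2^j$, where the $a_j$ are holomorphic on $\overline D$. Over $\partial D$ the sheets stay apart, so $|a_j|\le C\|f\|_\infty$ there. The maximum principle gives the same bound on $D$.
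\end{proof}

\section{Examples}

We end with three examples that illustrate the conditions in our results. An \emph{affine disc} is the intersection of $\bB$ with a complex line. By Lemma \ref{lem:invariance}, every affine disc $L$ satisfies $\cH_L=H^2(L)$ isometrically.

\begin{example}
Let $V\subset\bB_2$ be a locally finite union of distinct affine discs $L_n$, with Euclidean radii $R_n$. If $\sum R_n^2<\infty$, then $\sigma_V=\sum R_n^2m_n$, where $m_n$ is normalized arc length on $\partial L_n$. If $V$ is Carleson, then by \eqref{eq:volume} only boundedly many of the discs meet any pseudohyperbolic ball of a given radius. So by Corollary \ref{cor:plane}, $V$ is interpolating if and only if $\sum R_n^2m_n$ is a Carleson measure and there are no automorphisms $\Phi_k$ and indices $n_k\ne n_k'$ for which $\Phi_k(L_{n_k})$ and $\Phi_k(L_{n_k'})$ converge to the same disc. The discs are allowed to cross.
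\end{example}

Neither of the two conditions in Theorem \ref{thm:main}(3) implies the other.

\begin{example}
A separated sequence in a disc that violates the Blaschke condition has the local extension property and is not Carleson. The union of the disjoint affine discs $\{z_2=0\}$ and $\{z_2=1-z_1\}$ in $\bB_2$ is Carleson with constant $2$. The pseudohyperbolic distance between $(t,0)$ and $(t,1-t)$ tends to $0$ as $t\nearrow1$. So the function that equals $0$ on one disc and $1$ on the other violates the local extension property.
\end{example}

Finally, condition (3) of Corollary \ref{cor:plane} is no longer sufficient when $d\ge3$.

\begin{example}
Let $t_n=1-2^{-n}$ and $\eps_n=2^{-n}$, and let $V\subset\bB_3$ be the union of the affine discs
\[
L=\{z_2=z_3=0\},\qquad L_n=\{z_1=t_n,\ z_3=\eps_n(1-t_n^2)^{1/2}\}\quad(n\ge1).
\]
Expansion in powers of $(z_2,z_3)$ decomposes $H^2_3$ into spaces of functions of $z_1$ whose kernels are multiples of $(1-z_1\bar w_1)^{-j}$, $j\ge1$. Their normalized Gram matrices at the points $t_n$ are Schur powers of the one for $j=1$, so they are uniformly bounded. Hence $\sum_n\|P_{\{z_1=t_n\}}h\|^2\le C\|h\|^2$, and $V$ is Carleson.

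The discs $L_n$ are uniformly separated from each other. The pair $(L,L_n)$ is congruent to the pair $(L,\{z_1=0,\ z_3=\eps_n\})$, whose members come close only near the origin and have orthogonal directions there. So no limit of translates of $V$ has a multiple component. However, $L_n$ is disjoint from $L$ and comes within pseudohyperbolic distance $\eps_n$ of it. The characteristic function of $L$ is therefore a bounded holomorphic function on $V$ which is not a multiplier.
\end{example}

\end{document}
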